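\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Ha{\mathcal{H}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\E{\mathcal{E}}
\newcommand\F{\mathcal{F}}
\newcommand\CD{\mathcal{D}}
\newcommand\CK{\mathcal{K}}
\newcommand\one{\mathbf{1}}
\newcommand\bn{\mathbf{n}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\ext{\mathrm{d}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\dv}{div}

\title{Area minimising hypersurfaces mod $p$ admit genuine branch points}
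\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minter and Stanbury proved that an area minimising hypersurface mod $p$ has no branch points if its classical singularities are immersed. They asked whether, without this hypothesis, the support near a flat singular point still lies in finitely many smooth minimal hypersurfaces. We show that this fails for every even $p\geq 6$ and every dimension $n\geq 2$: the sheets can carry a term $r^4\log r$ along an $(n-2)$-dimensional branch set. For $n\geq 3$ they can carry a non-integer power $r^\gamma$ with $\gamma$ arbitrarily close to $2$.

In the positive direction, we lower their bound $n-3$ on the dimension of the non-immersed set to the optimal $n-7$ when only two distinct sheets, of arbitrary multiplicities, cross at each classical singularity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \& Main Results}

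For a hypersurface minimising area with integer coefficients, any point with a planar tangent cone is regular. With coefficients in $\Z_p$ two further kinds of point appear. At a \emph{classical singularity}, $p$ half-sheets (counted with multiplicity) meet along a common boundary. It is called \emph{immersed} if its tangent cone is a sum of hyperplanes. At a \emph{flat singular point}, which requires $p=2Q$ to be even, the tangent cone is a hyperplane of multiplicity $Q$ although the support is not embedded. A flat singular point is a \emph{branch point} if the hypersurface is not a finite sum of minimal graphs in any neighbourhood of it.

Minter and Stanbury \cite[Theorems 1.1 and 1.2]{MS} proved the following for an $n$-dimensional area minimising hypersurface mod $p$ all of whose classical singularities are immersed: it has no branch points, and it is smoothly immersed outside a closed set of dimension at most $n-3$. They knew of no branch point for any area minimising hypersurface mod $p$, and expected that any which exist are not ``genuine'', in the sense that the sheets should still extend smoothly through the point. Precisely, they asked whether the support is always locally contained in a finite union of smooth minimal hypersurfaces\footnote{In such statements, hypersurfaces are embedded, relatively closed and without boundary in the neighbourhood concerned.} near each flat singular point \cite[Question 4]{MS}, and near every point outside a set of dimension $n-7$ \cite[Question 7]{MS}. These are the natural forms of their two theorems with the immersion hypothesis removed. The analogous statement is true for tangent maps, which are assembled from harmonic polynomials.

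The aim of this paper is to answer both questions, in the negative.

\begin{theorem}\label{thm:log}
Let $p=2Q\geq 6$ and $n\geq 2$. There is an area minimising hypersurface $T$ mod $p$ in a ball of $\R^{n+1}$, with $\del^pT=0$, such that:
\begin{enumerate}
\item[\textnormal{(i)}] the flat singular points of $T$ form an $(n-2)$-dimensional disc, and every other singular point is classical, with four half-sheets of multiplicities $1,1,Q-1,Q-1$ in cyclic order;
\item[\textnormal{(ii)}] no flat singular point has a neighbourhood in which $\spt\|T\|$ lies in a finite union of $C^{3,1}$ hypersurfaces. In particular, every flat singular point is a branch point.
\end{enumerate}
\end{theorem}

The obstruction is explicit. When $n=2$, along each ray $0<\theta<\pi/2$ the sheets have the expansion
\begin{equation}\label{E:log}
u_i=c_ix_1x_2+\frac{Q-2}{3\pi Q\sqrt{Q(Q-1)}}\,r^4\log r\,\cos4\theta+O(r^4)
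\end{equation}
for certain constants $c_i$. Together with known results, Theorem \ref{thm:log} identifies the moduli for which branching occurs and the correct dimension in \cite[Question 7]{MS} for these moduli.

\begin{corollary}\label{cor:sharp}
Let $n\geq 2$ and $p\geq 2$.
\begin{enumerate}
\item[\textnormal{(i)}] There is an $n$-dimensional area minimising hypersurface mod $p$ with an interior branch point if and only if $p$ is even and $p\geq 6$.
\item[\textnormal{(ii)}] For such $p$, the interior points near which the support of a minimiser does not lie in finitely many smooth minimal hypersurfaces form a set of Hausdorff dimension at most $n-2$, and this bound is attained.
\end{enumerate}
\end{corollary}

From dimension three onwards the loss of regularity is greater, and non-integer powers appear.

\begin{theorem}\label{thm:power}
Let $p=2Q\geq 6$, $n\geq 3$ and $\gamma\in(2,\frac{13}{6}]$. There is an area minimising hypersurface $T$ mod $p$ in a ball about $0\in\R^{n+1}$, with $\del^pT=0$ and a branch point at $0$, one of whose sheets satisfies
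$$u_i(te)=a(e)t^2+b(e)t^\gamma+o(t^\gamma)\quad\text{as }t\downarrow0,\qquad b(e)\neq0,$$
for all $e$ in a non-empty open cone. For $\alpha>\gamma-2$, there is no neighbourhood of $0$ in which $\spt\|T\|$ lies in a finite union of $C^{2,\alpha}$ hypersurfaces. The tangent map at $0$ is nevertheless a sum of $Q$ harmonic polynomials.
\end{theorem}

Thus the $C^{1,1}$ regularity of the sheets anticipated in \cite[Section 4]{MS} cannot be raised to $C^{2,\alpha}$ for any $\alpha>0$. Moreover, the tangent map does not detect branching.

Our last result shows that merely reordering the multiplicities in Theorem \ref{thm:log}(i) leads to optimal regularity. It improves the bound $n-3$ of \cite[Theorem 1.2]{MS} in this case.

\begin{theorem}\label{thm:seven}
Let $T$ be an area minimising hypersurface mod $p=2Q$ in $B^{n+1}_2(0)$ with $\del^pT=0$. Suppose that each classical singularity has exactly four distinct half-sheets, with multiplicities of the form $a,b,a,b$ in cyclic order. Then, outside a closed set of Hausdorff dimension at most $n-7$, the varifold of $T$ is the sum of $Q$ smoothly embedded, two-sided, stable minimal hypersurfaces.
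\end{theorem}

\begin{remark}
The Simons cone shows that $n-7$ is sharp. The hypothesis of Theorem \ref{thm:seven} says exactly that each classical singularity is immersed with two distinct sheets. We have not been able to improve $n-3$ when three or more distinct sheets cross, so \cite[Question 1]{MS} is answered only in part.
\end{remark}

\textbf{Overview of the Proof.} We begin with a tangent map whose sheets are $c_i^+q$ over $\{q>0\}$ and $c_i^-q$ over $\{q<0\}$, where $q$ is a harmonic polynomial. We perturb it to an exact solution of the free boundary problem by a fixed point argument in weighted spaces. This follows the spirit of the construction of minimal hypersurfaces near cones by Caffarelli--Hardt--Simon \cite{CHS}.

Smoothness then fails for two different reasons. First, let the sheets be $c_i|x_1x_2|$ to leading order, and put $\kappa=\sum_ic_i^3$. The fourth order part of their sum must have Laplacian $2\kappa x_1x_2$ in the first quadrant, and inward normal derivative $\kappa r^3/2$ on its sides. For a polynomial, the boundary condition fixes the coefficients of $x_1^3x_2$ and $x_1x_2^3$, and the equation then forces $\kappa=0$. So if $\kappa\neq0$ a logarithm appears, as in the classical theory of corners \cite{Leh,Kon}. Second, when $Q\geq3$ some combinations of the sheets solve, to first order, a Dirichlet problem on a single nodal domain of $q$. For $n\geq3$ this problem has homogeneous solutions of non-integer degree.

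The main work is to show that these solutions minimise mod $p$. One cannot simply solve the Plateau problem instead, since a small perturbation may destroy the flat singular point. We extend the normals of the $2Q$ half-sheets to divergence-free unit fields. They fail to form a paired calibration \cite{Bra,LM} only by a scalar defect, which vanishes on the singular set. We then bound the effect of this defect by a small multiple of the tilt excess of the competitor, using a Hardy-type inequality. Absorbing errors into a tilt excess is also the idea behind the relative energy method of \cite{FHLS}.

\textbf{Structure of the Paper.} The rest of this section recalls some background and states two general results on which the examples rest. They are proved in Sections \ref{sec:existence} and \ref{sec:min}. The examples are built in Section \ref{sec:examples}. Section \ref{sec:immersed} contains the proof of Theorem \ref{thm:seven} and some open questions.

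\subsection{Background}

There are no flat singular points when $p=2$ \cite{All} or when $p$ is odd \cite{Whi86}, and no branch points when $p=4$ \cite{Whi79}. For $p=2Q$ the following is known.
\begin{enumerate}
\item[(A)] Near a flat singular point, a minimiser is a Lipschitz $Q$-valued graph over its unique tangent plane \cite{MW}.
\item[(B)] Outside a closed set of dimension at most $n-2$, every singular point is classical \cite[Theorem 1.3]{DHMSS22}; see also \cite{KMW}. At a classical singularity all half-sheets induce the same orientation on the common boundary \cite{DHMSS21}, and they are real analytic up to that boundary \cite{KNS,Kru}.
\item[(C)] Tangent maps at flat singular points have integer degree. After the average is subtracted, their sheets are multiples of one harmonic polynomial on each of its nodal domains \cite{DHMSS22}. For $n=2$, the minimiser is a $C^{1,\alpha}$ perturbation of such a map \cite{SSS}.
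\end{enumerate}
Stable minimal hypersurfaces with branch points modelled on $\mathrm{Re}(z^{3/2})$ were constructed in \cite{SW}. By (C), they do not minimise mod $p$.

We use the standard description of cycles mod $p$ of codimension one by partitions (see \cite[4.2.26]{Fed} and \cite{Whi96}). Let $O\subset\R^{n+1}$ be open and convex. A \emph{labelling} is a function $f:O\to\Z_p$ whose level sets have locally finite perimeter. Set
$$\A(f):=\int_{J_f}|f_{\rm front}-f_{\rm back}|_p\,\ext\Ha^n.$$
Here $J_f$ is the jump set, $f_{\rm front}$ and $f_{\rm back}$ are the two traces, and $|\cdot|_p$ is the distance to $0$ in the $p$-cycle. A rectifiable $n$-current $T$ with $\del^pT=0$ in $O$ is, mod $p$, the boundary of the $(n+1)$-chain defined by a labelling $f$, and its mass mod $p$ is $\A(f)$. If $T$ has multiplicity at most $p/2$, it is area minimising mod $p$ exactly when $\A(f)\leq\A(f')$ for all labellings $f'$ equal to $f$ outside a compact subset of $O$. By slicing, this property is preserved under products with $\R^k$.

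\subsection{Main Results for Junction Graphs}

Fix $n\geq2$ and $Q\geq2$. Write $(x,z)$ for points of $\R^n\times\R$, and put $r=|x|$ and $\one=(1,\dots,1)\in\R^Q$. The notation $g=O_k(r^\beta)$ means that $|D^jg|\leq Cr^{\beta-j}$ near $0$ for $0\leq j\leq k$.

A \emph{model} $(q,c)$ consists of:
\begin{itemize}
\item a homogeneous harmonic polynomial $q$ on $\R^n$ of degree $d\geq2$, with $Dq\neq0$ away from $0$;
\item unit vectors $c^\pm\in\R^Q$ orthogonal to $\one$, with $c_1^+\leq\dots\leq c_Q^+$ and $c_1^-\geq\dots\geq c_Q^-$.
\end{itemize}
Put $\Omega^\pm=\{x\neq0:\pm q(x)\geq0\}$. These cones have the common smooth boundary $Z=\{q=0\}\setminus\{0\}$. We work with pairs $g=(g^+,g^-)$ of functions on $\Omega^\pm$, omit the sign when a formula holds for both, and write $[g]=g^+-g^-$ on $Z$. Each $x\in\Omega^\pm$ is joined to $Z$ by an arc in $\Omega^\pm\cap\del B_r$ of length at most $Cr^{1-d}|q(x)|$. Hence
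\begin{equation}\label{E:vanish}
g|_Z=0\ \text{ and }\ Dg=O(r^{\beta-1})\qquad\Longrightarrow\qquad|g|\leq Cr^{\beta-d}|q|.
\end{equation}

Let $E^\pm=\{a\in\R^Q:a_i=a_j\text{ whenever }c_i^\pm=c_j^\pm\}$. Any $U^\pm:\Omega^\pm\to E^\pm$ splits orthogonally as
$$U=\psi c+h\one+U^\perp.$$
We call $U$ a \emph{profile} if $[\psi]=[h]=0$ and $U^\perp=0$ on $Z$.

\begin{defn}
Let $U=O_3(r^\gamma)$ be a $C^3$ profile near $0$, where $\gamma>d$. Its \emph{junction graph} is the pair $u=(u^+,u^-)$ defined near $0$ by
\begin{equation}\label{E:graph}
\Phi(x):=x-\psi\frac{Dq}{|Dq|^2},\qquad u\circ\Phi:=qc+h\one+U^\perp.
\end{equation}
The function $u^\pm$ has domain $G^\pm:=\Phi(\Omega^\pm)$, and we set $\Gamma:=\Phi(Z)$. We call $u$ \emph{stationary} if each $u_i^\pm$ solves the minimal surface equation and the upward unit normals $\nu_i^\pm$ of the graphs satisfy
\begin{equation}\label{E:balance}
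\sum_{i=1}^Q\nu_i^+=\sum_{i=1}^Q\nu_i^-\qquad\text{on }\Gamma.
\end{equation}
\end{defn}

The map $\Phi$ is continuous across $Z$ and $\Phi-\mathrm{id}=O_3(r^{1+\gamma-d})$ on each side. So near $0$ it is a bi-Lipschitz homeomorphism which restricts to $C^3$ diffeomorphisms $\Omega^\pm\to G^\pm$. The function $v:=u-qc$ satisfies
\begin{equation}\label{E:v}
v\circ\Phi=U+(q-\psi-q\circ\Phi)c=U+O_3(r^{2\gamma-d}),
\end{equation}
because the bracket vanishes to second order in $\psi$. In particular $v=O_3(r^\gamma)$. All $2Q$ functions $u_i^\pm$ agree on $\Gamma$. If $c_i=c_j$ then $u_i\equiv u_j$, and otherwise \eqref{E:vanish} gives
\begin{equation}\label{E:order}
(u_i-u_j)\circ\Phi=\big(c_i-c_j+O(r^{\gamma-d})\big)q.
\end{equation}
Thus $u_1\leq\dots\leq u_Q$ near $0$, and distinct sheets meet only over $\Gamma\cup\{0\}$. Over $\Gamma$, distinct sheets on the same side are transverse. Up to a global sign, the current
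$$T_u:=\sum_{i=1}^Q\big(\llbracket\graph u_i^+\rrbracket-\llbracket\graph u_i^-\rrbracket\big)$$
is the boundary mod $2Q$ of the labelling
\begin{equation}\label{E:f}
f(x,z):=\pm\#\{i:u_i^\pm(x)<z\}\qquad(x\in G^\pm).
\end{equation}
So $\del^{2Q}T_u=0$. The multiplicities of $T_u$ are less than $Q$, the points over $\Gamma$ are classical singularities, and $0$ is the only flat singular point.

\begin{theorem}\label{thm:existence}
Every model admits a stationary junction graph.
\end{theorem}

\begin{theorem}\label{thm:min}
If $u$ is a stationary junction graph, then $T_u$ is area minimising mod $2Q$ in $B^n_\delta(0)\times\R$ for some $\delta>0$.
\end{theorem}

In particular, every model is the tangent map of an area minimising hypersurface mod $2Q$.

\section{Proof of Theorem \ref{thm:existence} (Existence)}\label{sec:existence}

\subsection{The Equations on a Fixed Domain}

Let $N=Dq/|Dq|$. For a parameter $\tau\geq0$, put $W_i=(1+\tau|Du_i|^2)^{1/2}$ and define $\F_\tau=(\F^0_\tau,\F^1_\tau,\F^2_\tau)$ by
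\begin{align*}
\F_\tau^0(U)_i&:=\Big(\Delta u_i-\tau W_i^{-2}D^2u_i(Du_i,Du_i)\Big)\circ\Phi&&\text{on }\Omega^\pm,\\
\F_\tau^1(U)&:=N\cdot\Big[\sum_i\frac{Du_i}{W_i}\circ\Phi\Big]&&\text{on }Z,\\
\F_\tau^2(U)&:=\frac1{|Dq|}\Big[\sum_i\frac{|Du_i|^2}{W_i(1+W_i)}\circ\Phi\Big]&&\text{on }Z.
\end{align*}
By the chain rule and \eqref{E:graph}, $\F^0_\tau(U)$ is a smooth function of $(\tau,x,U,DU,D^2U)$ with values in $E^\pm$. The other two components are smooth functions of $(\tau,x,U^\pm,DU^\pm)$. Write $\F=\F_1$.

If $\F(U)=0$, then $u$ is stationary near $0$. Indeed, $\F^0=0$ is the minimal surface equation. For $\tau=1$ the summand in $\F^2$ is $1-1/W_i$, so $\F^1=\F^2=0$ says that $\sum\nu_i^+-\sum\nu_i^-$ is orthogonal to $(N,0)$ and $(0,1)$. This vector is also normal to the common boundary of the graphs. For small $r$, the tangent space of that boundary spans $\R^{n+1}$ together with $(N,0)$ and $(0,1)$, and \eqref{E:balance} follows.

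Since $\Delta q=0$, $c\cdot\one=0$ and $|c^+|=|c^-|=1$, at $\tau=0$ we have
$$\F_0(U)=\Big((\Delta v)\circ\Phi,\ \ N\cdot\big[D(\one\cdot v)\circ\Phi\big],\ \ |Dq|^{-1}\big[\big(Dq\cdot D(c\cdot v)+\tfrac12|Dv|^2\big)\circ\Phi\big]\Big).$$
Hence $\F_0(0)=0$ and, by \eqref{E:v}, the derivative of $\F_0$ at $U=0$ is
$$LU:=\big(\Delta U,\ Q[D_Nh],\ [D_N\psi]\big).$$

Let $A=\{\frac12\leq r\leq2\}$. We measure profiles and right-hand sides at scale $\rho$ by
\begin{align*}
|U|_\rho&:=\max_\pm\|U^\pm(\rho\,\cdot)\|_{C^{3,1/2}(A\cap\Omega^\pm)},\\
|(F,g_1,g_2)|_\rho&:=\rho^2\max_\pm\|F^\pm(\rho\,\cdot)\|_{C^{1,1/2}(A\cap\Omega^\pm)}+\rho\sum_{j=1}^2\|g_j(\rho\,\cdot)\|_{C^{2,1/2}(A\cap Z)}.
\end{align*}
Put $U_\rho=\rho^{-d}U(\rho\,\cdot)$ and $\tau=\rho^{2d-2}$. By homogeneity,
$$\F^0(U)(\rho x)=\rho^{d-2}\F^0_\tau(U_\rho)(x),\qquad\F^j(U)(\rho x)=\rho^{d-1}\F^j_\tau(U_\rho)(x)\quad(j=1,2).$$
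The map $(\tau,U_\rho)\mapsto\F_\tau(U_\rho)$ is smooth near $(0,0)$ between the above H\"older spaces on $A$. So, setting $R(U):=\F(U)-\F(0)-LU$, we obtain
\begin{align}
|\F(0)|_\rho&\leq C\rho^{3d-2},\label{E:F0}\\
|R(U)-R(U')|_\rho&\leq C\big(\rho^{2d-2}+\rho^{-d}|U|_\rho+\rho^{-d}|U'|_\rho\big)|U-U'|_\rho,\label{E:R}
\end{align}
whenever $\rho$ and the bracket in \eqref{E:R} are sufficiently small.

\subsection{The Linear Problem}

Let $\mathcal X_\beta$ be the Banach space of profiles on all of $\Omega^\pm$, with norm $\sup_{\rho>0}\rho^{-\beta}|U|_\rho$. Let $\mathcal Y_\beta$ be the corresponding space of triples $(F,g_1,g_2)$, where $F^\pm$ takes values in $E^\pm$. Call $\beta>2$ \emph{exceptional} if it is an integer or if $\beta(\beta+n-2)$ is a Dirichlet eigenvalue of $\{q\neq0\}\cap S^{n-1}$. The exceptional values are discrete.

\begin{lemma}\label{lem:linear}
If $\beta>2$ is not exceptional, then $L:\mathcal X_\beta\to\mathcal Y_\beta$ has a bounded right inverse $L^{-1}$.
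\end{lemma}

\begin{proof}
This belongs to the standard theory of elliptic problems on cones \cite{Kon}, and we recall the argument. Take data of norm one. The equations for $\psi$, $h$ and $U^\perp$ decouple.

The functions $\psi$ and $h$ each solve a scalar problem of the form $\Delta\psi=F$ on $\Omega^\pm$, $[\psi]=0$, $[D_N\psi]=g$. Equivalently, $\Delta\psi=\mu$, where $\mu=F\,\ext x+g\,\Ha^{n-1}|_Z$. Let $J=\lfloor\beta\rfloor$. Let $K(x,y)$ be the Newtonian kernel minus its Taylor polynomial of degree $J$ in $x$ at $x=0$; this polynomial is harmonic in $x$. Then
$$|K(x,y)|\leq C|x|^{J+1}|y|^{1-n-J}\ \text{ if }|y|\geq2|x|,\qquad|K(x,y)|\leq C|x|^J|y|^{2-n-J}\ \text{ if }|y|\leq\tfrac12|x|.$$
We have $|\mu|(B_{2\rho}\setminus B_\rho)\leq C\rho^{\beta+n-2}$ and $J<\beta<J+1$, and the singularity at $y=x$ is integrable on hypersurfaces. So $\psi(x)=\int K(x,y)\,\ext\mu(y)$ is a continuous solution with $|\psi|\leq Cr^\beta$. The Schauder estimates for volume and single layer potentials on each side of $Z$, applied on rescaled annuli, bound the full norm.

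Each component of $U^\perp$ solves $\Delta a=F$ in $\Omega^\pm$ with $a=0$ on $Z$. Put $t=\log r$ and expand $r^{-\beta}a$ and $r^{2-\beta}F$ in Dirichlet eigenfunctions of $\Omega^\pm\cap S^{n-1}$, with eigenvalues $\lambda_k$. The coefficients must satisfy
$$(\del_t+\beta-\gamma_k)(\del_t+\beta-\gamma_k')a_k=F_k,$$
where $\gamma_k'<0<\gamma_k$ are the roots of $\gamma(\gamma+n-2)=\lambda_k$. As $\beta$ is not exceptional, these operators have fundamental solutions bounded by $Ce^{-|t|/C}$, uniformly in $k$. Convolution and Minkowski's inequality give a solution with $\|a(r\,\cdot)\|_{L^2(\Omega^\pm\cap S^{n-1})}\leq Cr^\beta$. Local $W^{2,2}$ and Schauder estimates up to $Z$ finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:existence}}

We prove a more precise statement, which allows us to prescribe a further term in the expansion.

\begin{prop}\label{prop:correct}
Let $d<\gamma\leq\beta<\beta'\leq\min\{2\gamma-d,\gamma+2d-2\}$, with $\beta$ not exceptional. Let $U_0$ be a profile such that, for small $\rho$,
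$$|U_0|_\rho\leq C\rho^\gamma\qquad\text{and}\qquad|\F(0)+LU_0|_\rho\leq C\rho^{\beta'}.$$
Then there is $V\in\mathcal X_\beta$ for which the junction graph $u$ of $U_0+V$ is stationary near $0$. Along each ray in $\{q\neq0\}$,
\begin{equation}\label{E:expansion}
u=qc+U_0+O(r^\beta).
\end{equation}
\end{prop}

\begin{proof}
Let $\zeta_\delta=\zeta(r/\delta)$, where $\zeta$ is smooth, $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. On the closed unit ball of $\mathcal X_\beta$, define
$$\mathcal T(V):=-L^{-1}\Big(\zeta_\delta\big(\F(0)+LU_0+R(U_0+V)\big)\Big).$$
Only scales $\rho\leq4\delta$ contribute, and there $|U_0+V|_\rho\leq C\rho^\gamma$. By \eqref{E:R},
$$|R(U_0)|_\rho\leq C(\rho^{\gamma+2d-2}+\rho^{2\gamma-d})\leq C\rho^{\beta'},$$
so $\|\mathcal T(0)\|\leq C\delta^{\beta'-\beta}$. Also by \eqref{E:R}, $\mathcal T$ has Lipschitz constant at most $C(\delta^{2d-2}+\delta^{\gamma-d})$. For small $\delta$ it therefore has a fixed point $V$, and $U=U_0+V$ solves $\F(U)=0$ in $B_\delta$.

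Finally, $|\Phi^{-1}(x)-x|\leq Cr^{1+\gamma-d}$ and $|DU|\leq Cr^{\gamma-1}$. So along a ray in $\{q\neq0\}$, \eqref{E:v} gives $v=U+O(r^{2\gamma-d})$, which implies \eqref{E:expansion}.
\end{proof}

By \eqref{E:F0}, Theorem \ref{thm:existence} follows on taking $U_0=0$, any non-exceptional $\gamma=\beta\in(d,3d-2)$, and $\beta'$ slightly larger than $\beta$. \qed

\section{Proof of Theorem \ref{thm:min} (Minimality)}\label{sec:min}

Let $u$ be a stationary junction graph. After decreasing $\gamma$, we may write $\gamma=d+2\eta$ with $0<\eta\leq1$. In particular $\gamma\leq3d-2$. We work over $B_\delta=B_\delta^n(0)$ with $\delta\leq1$ small. Constants may depend on $u$, but not on $\delta$ or on the competitor.

Define the signed thickness
$$w:=\frac{u_Q-u_1}{c_Q-c_1}\qquad\text{on }G^\pm.$$
It is Lipschitz, vanishes on $\Gamma$, and $\pm w\geq0$ on $G^\pm$. By \eqref{E:v} and \eqref{E:order},
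\begin{equation}\label{E:w}
Dw=Dq+O(r^{\gamma-1}),\qquad w\circ\Phi=(1+O(r^{2\eta}))q.
\end{equation}

\subsection{An Approximate Calibration}

\begin{lemma}\label{lem:fields}
The normals $\nu_i^\pm$ extend to Lipschitz, divergence-free unit vector fields on $B_\delta\times\R$ of the form
$$\nu_i^\pm=\Big(-\sigma_i^\pm(x),\sqrt{1-|\sigma_i^\pm(x)|^2}\Big),\qquad\sigma_i^\pm=c_i^\pm Dq+O_1(r^{\gamma-1}),$$
such that
\begin{equation}\label{E:defect}
\sum_i\nu_i^+-\sum_i\nu_i^-=(0,\CD(x)),\qquad|\CD|\leq Cr^{\gamma-2}|w|.
\end{equation}
\end{lemma}

\begin{proof}
On $G^\pm$ let $\sigma_i=Du_i/\sqrt{1+|Du_i|^2}$. This field is divergence-free, and $\sigma_i=c_iDq+O_2(r^{\gamma-1})$ since $\gamma\leq3d-2$. By \eqref{E:balance}, the mean $\bar\sigma=Q^{-1}\sum_i\sigma_i$ is continuous across $\Gamma$. It is therefore Lipschitz and divergence-free on $B_\delta$, and $\bar\sigma=O_1(r^{\gamma-1})$. The remainders
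$$\xi_i^\pm:=\sigma_i^\pm-c_i^\pm Dq-\bar\sigma=O_2(r^{\gamma-1})$$
are divergence-free on $G^\pm$ and satisfy $\sum_i\xi_i^\pm=0$.

We extend them as follows. Higher order reflection across $Z$ within each sphere, followed by an angular cut-off, is a linear extension operator from $\Omega^\pm$ to $\R^n\setminus\{0\}$. It can be chosen to preserve all bounds $O_k(r^\beta)$ with $k\leq3$. Applying it to $\psi^\pm$ extends $\Phi|_{\Omega^\pm}$ to a diffeomorphism $\Phi^\pm=\mathrm{id}+O_3(r^{1+2\eta})$ between punctured neighbourhoods of $0$.

Regard $\xi_i^\pm$ as a closed $(n-1)$-form and pull it back to the cone $\Omega^\pm$. The radial homotopy formula gives a primitive which is $O_2(r^\gamma)$. Extend the coefficients of this primitive, take the exterior derivative, and push forward by $\Phi^\pm$. The result is a divergence-free extension of $\xi_i^\pm$ which is $O_1(r^{\gamma-1})$. As $\gamma>2$, it is Lipschitz across $0$. The procedure is linear, so the extensions still sum to zero.

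Now define $\sigma_i^\pm:=c_i^\pm Dq+\bar\sigma+\xi_i^\pm$ on all of $B_\delta$. The fields $\nu_i^\pm$ are independent of $z$, and hence divergence-free. Since $\sum_i\sigma_i^+=Q\bar\sigma=\sum_i\sigma_i^-$, the difference in \eqref{E:defect} is vertical. As $|c^\pm|=1$,
$$\sum_i\sqrt{1-|\sigma_i^\pm|^2}=Q-\tfrac12|Dq|^2+O_1(r^{d+\gamma-2})+O_1(r^{4d-4}).$$
Thus $\CD=O_1(r^{d+\gamma-2})$. Moreover $\CD=0$ on $\Gamma$, by \eqref{E:balance}. Applying \eqref{E:vanish} to $\CD\circ\Phi$ and using \eqref{E:w} proves \eqref{E:defect}.
\end{proof}

\subsection{A Hardy-Type Inequality}

The defect will matter only where a competitor changes the sign of the thickness. The next lemma controls that region.

\begin{lemma}\label{lem:hardy}
Given $C_0$, there is $C$ such that the following holds for small $\delta$. Let $\phi\in BV(B_\delta)$ have compact support, and put $\B=\{x\in B_\delta:|w|\leq|\phi|\}$. Suppose that
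\begin{equation}\label{E:Dphi}
|D\phi|\leq\big(F+C_0r^{\gamma-1}1_\B\big)\,\ext x+\mathfrak m
\end{equation}
for a non-negative $F\in L^2(B_\delta)$ and a finite non-negative measure $\mathfrak m$. Then
$$\int_\B r^{d-2+\eta}|w|\leq C\big(\|F\|_{L^2}^2+\mathfrak m(B_\delta)\big).$$
\end{lemma}

\begin{proof}
Fix $K$ with $|w|\leq Kr^d$. Let a subscript $\eps$ denote mollification, and set $g=2\min\{|\phi_\eps|,Kr^d\}$. For small $\eps$ this function is Lipschitz with compact support in $B_\delta$. Define
$$I=\int r^{\eta-1}g|D\phi_\eps|,\qquad H=\int r^{\eta-2}g^2,\qquad J=\int_{\{|w|<g\}}r^{d-2+\eta}g.$$
Almost everywhere, $\del_rg\geq-2|D\phi_\eps|$ and $|Dg|\leq2|D\phi_\eps|+d\,r^{-1}g$. Integrating $\dv(r^{\eta-2}g^2x)$, we get
\begin{equation}\label{E:H}
(n-2+\eta)H=-2\int r^{\eta-1}g\,\del_rg\leq4I,\qquad\text{and hence}\qquad\int r^{\eta-1}g|Dg|\leq CI.
\end{equation}

Next let $\Psi=g\max\{-g,\min\{w,g\}\}$ and $X=r^{\eta-d}Dq$. Then, almost everywhere,
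$$|\Psi|\leq g^2,\qquad\big|D\Psi-1_{\{|w|<g\}}\,g\,Dw\big|\leq2g|Dg|,\qquad|X|+r|\dv X|\leq Cr^{\eta-1}.$$
By \eqref{E:w}, $Dw\cdot X\geq C^{-1}r^{d-2+\eta}$ for small $\delta$. So $\int\dv(\Psi X)=0$ and \eqref{E:H} give $J\leq CI$.

Since $r\leq1$ and $r^{\eta-1}g\leq2K$, hypothesis \eqref{E:Dphi} gives
$$I\leq H^{1/2}\|F\|_{L^2}+2K\mathfrak m(B_\delta)+C_0I',\qquad I':=\int r^{\eta-1}g\,(r^{\gamma-1}1_\B)_\eps.$$
Using $H\leq CI$ and $J\leq CI$, we conclude that
\begin{equation}\label{E:J}
J\leq C\big(\|F\|_{L^2}^2+\mathfrak m(B_\delta)+I'\big).
\end{equation}

Let $\eps\to0$, so that $g\to g_0:=2\min\{|\phi|,Kr^d\}$ almost everywhere. Put $J_0=\int_\B r^{d-2+\eta}g_0$. On $\B$ we have $|w|\leq g_0/2$. So at almost every point of $\B\cap\{g_0>0\}$ we eventually have $|w|<g$, and Fatou's lemma gives $J_0\leq\liminf J$. Also
$$I'\to\int_\B r^{\gamma-2+\eta}g_0\leq\delta^{2\eta}J_0.$$
For small $\delta$ this term is absorbed in \eqref{E:J}. The lemma follows, as $|w|\leq g_0$ on $\B$.
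\end{proof}

\subsection{Proof of Theorem \ref{thm:min}}

Let $f$ be the labelling \eqref{E:f}, and let $f'$ be a labelling with $\A(f')<\infty$ which equals $f$ outside a compact subset of $B_\delta\times\R$. We assume $\delta$ is so small that each $\nu_i^\pm$ has vertical component at least $\frac12$. Write $\pi(x,z)=x$, and use subscripts $x$ and $z$ for horizontal and vertical components.

\textbf{Step 1:} \emph{the excess.} View the cycle $\Z_{2Q}$ as two chains directed from $0$ to $Q$. For $1\leq i\leq Q$, the edge $(i,\pm)$ runs from $\pm(i-1)$ to $\pm i$. Fix one shortest path for each unordered pair of labels.

At a point of $J_{f'}$, let $\bn$ be the unit normal pointing to the front side, and follow the chosen path from $f'_{\rm back}$ to $f'_{\rm front}$. Let $m_i^\pm\in\{-1,0,1\}$ be the signed number of times it crosses the edge $(i,\pm)$. Define
$$\bn_i^\pm:=m_i^\pm\bn,\qquad\mu_i^\pm:=\bn_i^\pm\,\Ha^n|_{J_{f'}}.$$
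The total mass of $\sum_{i,\pm}|\mu_i^\pm|$ is $\A(f')$. Counting arrivals at and departures from each label gives
\begin{equation}\label{E:kirchhoff}
D1_{\{f'=\pm i\}}=\mu_i^\pm-\mu_{i+1}^\pm\quad(1\leq i<Q),\qquad D1_{\{f'=0\}}=-\mu_1^+-\mu_1^-.
\end{equation}
Define the excess by
$$\mathfrak e:=\pi_\#\sum_{i,\pm}\big(|\mu_i^\pm|-\nu_i^\pm\cdot\mu_i^\pm\big)=\tfrac12\,\pi_\#\sum_{i,\pm}|\bn_i^\pm-\nu_i^\pm|^2|\mu_i^\pm|,\qquad\E:=\mathfrak e(B_\delta).$$
For $f$ itself, $\mu_i^\pm$ is $\nu_i^\pm\Ha^n$ restricted to $\graph u_i^\pm$, and the excess vanishes.

Let $\dot\mu_i^\pm$ be the measure for $f'$ minus the measure for $f$. By \eqref{E:kirchhoff}, $\dot\mu_i^+-\dot\mu_1^+$ and $\dot\mu_i^-+\dot\mu_1^+$ are gradients of compactly supported $BV$ functions. They therefore annihilate divergence-free Lipschitz fields, and \eqref{E:defect} gives
\begin{equation}\label{E:energy}
\A(f')-\A(f)=\E+\sum_{i,\pm}\int\nu_i^\pm\cdot\ext\dot\mu_i^\pm=\E+\int\CD\,\ext(\dot\mu_1^+)_z.
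\end{equation}

\textbf{Step 2:} \emph{vertical slices.} We use the slicing theory of $BV$ functions \cite[Section 3.11]{AFP}. For almost every $x$, the function $f'(x,\cdot)$ has finitely many jumps. The chosen paths at these jumps, taken in order of increasing $z$, form a walk from $0$ to $Q$. This walk crosses each edge $(i,+)$ the same net number of times $m(x)$, and each edge $(i,-)$ a net $1-m(x)$ times. By the area formula,
\begin{equation}\label{E:push}
\pi_\#(\mu_i^+)_z=m\,\ext x,\qquad\pi_\#(\mu_i^-)_z=(1-m)\,\ext x.
\end{equation}
The last integral in \eqref{E:energy} is therefore $\int\CD\,\omega\,\ext x$, where $\omega:=m-1_{G^+}$.

Let $b(x)$ be the number of steps of the walk which go against the direction of their edge. The walk has $Q+2b$ steps. Also $-b\leq m\leq1+b$, so $|\omega|\leq1+b$. At a backward step, $\bn_i^\pm$ points downwards, so $|\bn_i^\pm-\nu_i^\pm|\geq\frac12$. This gives the first inequality in
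\begin{equation}\label{E:mass}
b\,\ext x\leq8\,\mathfrak e,\qquad\pi_\#\sum_{i,\pm}|\mu_i^\pm|\leq4(Q+2b)\,\ext x+32\,\mathfrak e\leq C(\ext x+\mathfrak e).
\end{equation}
For the second, note that the vertical component of $\bn_i^\pm$ is at least $\frac14$ wherever $|\bn_i^\pm-\nu_i^\pm|\leq\frac14$. The rest of $|\mu_i^\pm|$ is controlled by the excess.

\textbf{Step 3:} \emph{the thickness of the competitor.} Let $t^\pm(x)$ be the length of the set of $z$ with $f'(x,z)\in\{\pm1,\dots,\pm(Q-1)\}$, where the same sign is taken throughout. Set
$$w':=\frac{t^+}{c_Q^+-c_1^+}+\frac{t^-}{c_Q^--c_1^-},\qquad\phi:=w'-w,\qquad\B:=\{|w|\leq|\phi|\}.$$
The same formula applied to $f$ returns $w$, so $\phi$ has compact support. The first denominator is positive and the second is negative.

Suppose $b(x)=0$ and $\omega(x)\neq0$, with $x\in G^\pm$. Then the walk runs monotonically along the chain of the opposite sign, so $t^\pm(x)=0$. Hence $w(x)w'(x)\leq0$, and $x\in\B$. It follows that
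\begin{equation}\label{E:omega}
|\omega|\leq1_\B+2b\qquad\text{almost everywhere}.
\end{equation}

We now verify \eqref{E:Dphi}. Summing \eqref{E:kirchhoff} and integrating in $z$ gives $Dt^\pm=\pi_\#(\mu_1^\pm-\mu_Q^\pm)_x$. Let $P_i=\sigma_i/\sqrt{1-|\sigma_i|^2}$, so that $(\nu_i)_x+P_i(\nu_i)_z=0$. Then
$$\big|(\mu_i)_x+P_i(\mu_i)_z\big|\leq C|\bn_i-\nu_i|\,|\mu_i|.$$
Put $S^\pm=(P_Q^\pm-P_1^\pm)/(c_Q^\pm-c_1^\pm)$. By \eqref{E:push},
$$\big|Dw'-\big(mS^++(1-m)S^-\big)\ext x\big|\leq C\mathfrak s,\qquad\mathfrak s:=\pi_\#\sum_{i,\pm}|\bn_i^\pm-\nu_i^\pm|\,|\mu_i^\pm|.$$
We have $Dw=S^\pm$ on $G^\pm$, and $S^\pm=Dq+O(r^{\gamma-1})$ on all of $B_\delta$. Therefore
\begin{equation}\label{E:Dphi2}
|D\phi|\leq|\omega||S^+-S^-|\,\ext x+C\mathfrak s\leq Cr^{\gamma-1}1_\B\,\ext x+C\mathfrak e+C\mathfrak s,
\end{equation}
where we used \eqref{E:omega} and \eqref{E:mass}.

By the Cauchy--Schwarz inequality and \eqref{E:mass}, every Borel function $g\geq0$ satisfies
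$$\int g\,\ext\mathfrak s\leq C\E^{1/2}\|g\|_{L^2(\ext x+\mathfrak e)}.$$
So $\mathfrak s=F_0\,(\ext x+\mathfrak e)$ for some $F_0$ with $\|F_0\|^2_{L^2(\ext x+\mathfrak e)}\leq C\E$. In particular $\int F_0\,\ext\mathfrak e\leq C\E$. Thus \eqref{E:Dphi2} has the form \eqref{E:Dphi}, with $F=CF_0$ and $\mathfrak m=C(1+F_0)\mathfrak e$, and
$$\|F\|_{L^2}^2+\mathfrak m(B_\delta)\leq C\E.$$

\textbf{Step 4:} \emph{conclusion.} Combining \eqref{E:defect}, \eqref{E:omega}, \eqref{E:mass} and Lemma \ref{lem:hardy},
$$\int|\CD||\omega|\leq C\delta^\eta\int_\B r^{d-2+\eta}|w|+16\,\E\sup_{B_\delta}|\CD|\leq C\delta^\eta\E.$$
By \eqref{E:energy}, $\A(f')-\A(f)\geq(1-C\delta^\eta)\E$. This is non-negative once $\delta$ is small, and the choice of $\delta$ does not depend on $f'$. \qed

\section{Proof of Theorems \ref{thm:log} \& \ref{thm:power} (Branch Points)}\label{sec:examples}

We first record how to rule out a covering by regular hypersurfaces.

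\begin{lemma}\label{lem:cover}
Let $K\subset\R^n$ be a non-empty open cone, $k\geq1$ and $\alpha\in(0,1]$. Let $M_1,\dots,M_N$ be $C^{k,\alpha}$ hypersurfaces in a neighbourhood of $0\in\R^{n+1}$. Suppose that, for each $e\in K$, we have $g(te)=o(t)$ and $(te,g(te))\in\bigcup_lM_l$ for all small $t>0$. Then there are $e\in K$, a polynomial $P$ of degree at most $k$, and $t_j\downarrow0$ such that $|g(t_je)-P(t_j)|\leq Ct_j^{k+\alpha}$.
\end{lemma}

\begin{proof}
Discard those $M_l$ which miss $0$. Choose a non-zero $e\in K$ such that $(e,0)$ lies in no non-horizontal tangent space $T_0M_l$; this excludes only finitely many hyperplanes. Some $M_l$ contains $(t_je,g(t_je))$ for a sequence $t_j\downarrow0$. Then $(e,0)\in T_0M_l$, so $T_0M_l$ is horizontal. Near $0$, $M_l$ is thus the graph of a $C^{k,\alpha}$ function, and we apply Taylor's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
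First let $n=2$. Take $q=x_1x_2$, so that $d=2$, $|Dq|=r$, and $Z$ consists of the four coordinate half-axes. Let
$$c^\pm=\pm a,\qquad a:=\frac{(-1,\dots,-1,Q-1)}{\sqrt{Q(Q-1)}},\qquad\kappa:=\sum_ia_i^3=\frac{Q-2}{\sqrt{Q(Q-1)}}>0.$$
The sheets of the model are $a_i|x_1x_2|$. Direct substitution gives
\begin{align*}
\F^0(0)_i&=-\frac{2a_i^3|x_1x_2|}{1+a_i^2r^2}=-2a_i^3|x_1x_2|+O(r^4),\\
\F^1(0)&=2\sum_i\frac{a_ir}{\sqrt{1+a_i^2r^2}}=-\kappa r^3+O(r^5),\qquad\qquad\F^2(0)=0,
\end{align*}
with the corresponding bounds on all derivatives of the errors.

On the first quadrant, define
$$\Lambda:=r^4\Big(\log r\,\cos4\theta-\big(\theta-\tfrac\pi4\big)\sin4\theta\Big).$$
This is the real part of $\zeta^4(\log\zeta-\mathrm{i}\pi/4)$, where $\zeta=x_1+\mathrm{i}x_2$, so it is harmonic. Its inward normal derivative equals $\pi r^3$ on both sides of the quadrant. Extend $\Lambda$ evenly in $x_1$ and in $x_2$, and set
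$$(U_0)_i:=\frac{a_i^3}{6}|x_1x_2|r^2+\frac{\kappa}{3\pi Q}\Lambda.$$
This is a profile, with
$$\psi=\tfrac16\Big(\sum_ia_i^4\Big)x_1x_2r^2,\qquad Qh=\frac\kappa6|x_1x_2|r^2+\frac{\kappa}{3\pi}\Lambda.$$
Since $\Delta(x_1x_2r^2)=12x_1x_2$, we find
$$\Delta(U_0)_i=2a_i^3|x_1x_2|,\qquad Q[D_Nh]=2\Big(\frac\kappa6+\frac\kappa3\Big)r^3=\kappa r^3,\qquad[D_N\psi]=0.$$
Hence $|\F(0)+LU_0|_\rho\leq C\rho^6$, while $|U_0|_\rho\leq C\rho^4|\log\rho|$ for small $\rho$.

Apply Proposition \ref{prop:correct} with $\gamma=\frac{15}4$, $\beta=5+\frac14$ and $\beta'=5+\frac12$. This is allowed because the Dirichlet exponents of a quadrant are even integers. We obtain a stationary junction graph $u$, and \eqref{E:expansion} gives \eqref{E:log}. By Theorem \ref{thm:min}, $T_u$ is area minimising mod $p$ near $0$.

For general $n$, let $T$ be the restriction of $T_u\times\llbracket\R^{n-2}\rrbracket$ to a small ball about $0$. Then (i) holds by construction. By translation invariance it suffices to prove (ii) at $0$. Let $K=\{x\in\R^n:x_1,x_2>0,\ \cos4\theta\neq0\}$. For $e\in K$,
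$$u_Q(te)=A(e)t^2+B(e)t^4\log t+O(t^4),\qquad B(e)\neq0.$$
If (ii) failed, Lemma \ref{lem:cover} would give $e\in K$ and a cubic polynomial $P$ with $u_Q(t_je)-P(t_j)=O(t_j^4)$. This forces $P(t)=A(e)t^2$. But then $B(e)\log t_j$ is bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
For $p$ odd and for $p=2,4$ there are no branch points, by \cite{Whi86,All,Whi79}. At a classical singularity each half-sheet is analytic up to the boundary by (B), so it continues to a minimal hypersurface without boundary. The upper bound in (ii) thus follows from the dimension bound in (B). Theorem \ref{thm:log} gives the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
First let $n=3$. For $0<s\leq\frac12$, consider the non-degenerate harmonic quadratic
$$q_s=(1-s)x_3^2+sx_2^2-x_1^2.$$
Let $\Sigma_s=\{q_s>0\}\cap S^2$, and let $\lambda(s)$ be the first Dirichlet eigenvalue of $\Sigma_s\cap\{x_3>0\}$. Odd reflection of the first eigenfunction gives a Dirichlet eigenfunction $\varphi$ of $\Sigma_s$. It is smooth up to the boundary and positive where $x_3>0$. We note three facts.
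\begin{enumerate}
\item[(a)] $\lambda$ is continuous. Indeed, the domains are images of one another under the diffeomorphisms of $S^2$ induced by positive diagonal matrices depending smoothly on $s$.
\item[(b)] $\limsup_{s\downarrow0}\lambda(s)\leq6$. Each compact subset of the lune $\{x_3>|x_1|\}$ lies in $\Sigma_s$ for small $s$, and the lune has first eigenfunction $x_3^2-x_1^2$, with eigenvalue $6$.
\item[(c)] $\lambda(\frac12)\geq7$. The band $\Sigma_{1/2}$ is invariant under rotations about the $x_1$-axis. So is its first eigenfunction $q_{1/2}$, which has eigenvalue $6$. Hence the derivative of $\varphi$ along meridians contributes at least $6\int\varphi^2$ to $\int|\nabla\varphi|^2$. As $\varphi$ is odd in $x_3$, it has mean zero on each parallel. By Wirtinger's inequality, the derivative along parallels contributes at least $\int\varphi^2$.
\end{enumerate}
Since $6<\gamma(\gamma+1)<7$, we can choose $s$ with $\lambda(s)=\gamma(\gamma+1)$. Put $q=q_s$. Then $r^\gamma\varphi$ is harmonic in $\Omega^+$ and vanishes on $Z$.

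Let $c^+$ be a unit vector orthogonal to $\one$ with strictly increasing entries, and let $c^-$ have the same entries in reverse order. The model is then the sum of the $Q$ harmonic polynomials $c_i^+q$. As $Q\geq3$, there is a non-zero $a\in\R^Q$ orthogonal to both $c^+$ and $\one$. Set
$$U_0^+:=r^\gamma\varphi\,a,\qquad U_0^-:=0.$$
This is a profile with $\psi=h=0$, and $LU_0=0$. By \eqref{E:F0}, $|\F(0)|_\rho\leq C\rho^4$. So Proposition \ref{prop:correct} applies with $\beta'=2\gamma-2$ and any non-exceptional $\beta\in(\gamma,2\gamma-2)$. It gives a stationary junction graph with
$$u_i=c_i^+q+a_ir^\gamma\varphi+O(r^\beta)\qquad\text{along each ray in }\{q>0\}.$$
By Theorem \ref{thm:min}, $T_u$ is area minimising mod $p$ near $0$.

For general $n$, take the product with $\R^{n-3}$. Choose $i$ with $a_i\neq0$. The required expansion then holds on the cone $K=\{q>0,\ x_3>0\}$. For $e\in K$ and $2+\alpha>\gamma$, no quadratic polynomial approximates $u_i(te)$ to order $t^{2+\alpha}$ along a sequence $t_j\downarrow0$. Lemma \ref{lem:cover} therefore excludes a covering by $C^{2,\alpha}$ hypersurfaces, and in particular $0$ is a branch point.
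\end{proof}

\section{The Immersed Case \& Open Questions}\label{sec:immersed}

The following proof adapts the decomposition used by White for $p=4$ \cite{Whi79}. Here we show only that the pieces are stable, rather than minimising.

\begin{proof}[Proof of Theorem \ref{thm:seven}]
At a classical singularity, the four conormals weighted by their multiplicities sum to zero. In cyclic order they form a convex quadrilateral with side lengths $a,b,a,b$, which is a parallelogram. So the singularity is immersed, with two distinct sheets.

By \cite[Theorem 1.2 and Section 3]{MS}, there is a closed set $S$ of dimension at most $n-3$ outside which every singular point is classical or flat. Let $\CK$ be the set of flat singular points. By \cite[Theorem 1.10]{MS} and its proof, near a point of $\CK$ the varifold is a sum of $Q$ minimal graphs. There $\CK$ lies in the set where two distinct graphs touch, which is an analytic set of dimension at most $n-2$. So $\CK$ has locally finite $\Ha^{n-2}$ measure away from $S$.

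Let $f$ be a labelling for $T$, and for $1\leq j\leq Q$ put $E_j=\{f\in\{j,\dots,j+Q-1\}\}$. Two labels $k,l$ are separated by exactly $|k-l|_p$ of these $Q$ arcs of $\Z_p$. Hence the varifold of $T$ is the sum of the multiplicity one boundaries $\del E_j$, where $\del E_j$ denotes the support of the perimeter measure.

Each $\del E_j\setminus S$ is a smoothly embedded minimal hypersurface. This is clear at regular points. Around a classical singularity the label advances by one at each of the $2Q$ half-sheets, counted with multiplicity, by (B). So $\del E_j$ consists of two half-sheets which are $Q$ places apart, and these form one smooth sheet. Near a point of $\CK$, the label runs monotonically through half of the cycle along almost every line normal to the tangent plane. So $\del E_j$ is the graph of one of the functions defined in \cite[(2.1)]{MS}, and these are the minimal graphs mentioned above.

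Let $M$ be a component of $\del E_j\setminus S$, with unit normal $\nu$, and let $\zeta\in C_c^\infty(M\setminus\CK)$. By unique continuation, a component of any $\del E_l\setminus S$ either equals $M$ or meets $M$ only at singular points of $T$. At each singular point in $\spt\zeta$, exactly one sheet distinct from $M$ passes through, and it does so transversely. A partition of unity therefore gives a vector field $X$, compactly supported away from $S\cup\CK$, with $X\cdot\nu=\zeta$ on $M$ and with $X$ tangent to every component other than $M$. The flow of $X$ preserves these other components. As $T$ is minimising, the second variation formula gives
$$\int_M|A_M|^2\zeta^2\leq\int_M|\nabla\zeta|^2.$$
Sets of locally finite $\Ha^{n-2}$ measure have zero $2$-capacity, so this inequality extends to all $\zeta\in C_c^\infty(M)$.

Thus $\del E_j\setminus S$ is an embedded, two-sided, stable minimal hypersurface of locally finite area, and $\Ha^{n-2}(S)=0$. By the theorem of Schoen--Simon \cite{SS}, the closure of such a hypersurface is smoothly embedded outside a closed set of dimension at most $n-7$. The union of these sets over $j$ is the required exceptional set.
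\end{proof}

If three distinct sheets cross along a common submanifold, their normals are linearly dependent there. An ambient deformation then cannot move one sheet while preserving the other two, and the above argument stops. The general case of \cite[Question 1]{MS} therefore remains open, as does \cite[Question 7]{MS} for odd $p$. Our examples suggest two further questions.

\textbf{Question A:} When $n=2$, does the support near a flat singular point always lie in finitely many $C^{3,\alpha}$ surfaces, for every $\alpha<1$? By Theorem \ref{thm:log}, $\alpha=1$ is impossible.

\textbf{Question B:} Is the second fundamental form of the regular part always bounded near a flat singular point? It is bounded in all the examples constructed here.

\end{document}
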